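\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,amsfonts}
\usepackage[hmargin=3cm,vmargin=3.5cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\def\R{\mathbb R}
\def\Q{\mathbb Q}
\def\Z{\mathbb Z}
\def\F{\mathbb F_2}
\def\HH{\mathcal H}
\def\oH{\overline{H}}
\def\lra{\longrightarrow}
\newcommand{\brak}[1]{\langle #1\rangle}

\title[Foam evaluation, Thurston norm and adjunction]{Foam evaluation in three-manifolds, the Thurston norm and adjunction inequalities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We evaluate foams in an oriented three-manifold while recording the homology classes of their monochrome surfaces, and find that the order of vanishing of the result is controlled by the Thurston norm. We apply the $GL(2)$ version of this argument to the skein lasagna $s$-invariant of four-manifolds, in characteristic two. The invariant of $Y\times[0,1]$ determines the Thurston norm of every closed oriented three-manifold $Y$. Rasmussen's genus bound holds for null-homologous surfaces in every closed oriented four-manifold that fibers over the circle. For circle bundles over aspherical fibered three-manifolds, such as $T^4$ and $\Sigma_g\times T^2$, we prove a sharp lower bound valid in all homology classes. Kronheimer's adjunction inequality for these manifolds then follows from link homology, without gauge theory.
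\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Link homology and surfaces in four-manifolds}

Rasmussen~\cite{Ra} extracted from Khovanov homology an integer $s(K)$ that bounds the genus of surfaces in the four-ball with boundary $K$. Morrison, Walker and Wedrich~\cite{MWW1,MWW2} extended link homology to all smooth oriented four-manifolds by means of skein lasagna modules. From these modules Ren and Willis~\cite{ReW} obtained a diffeomorphism invariant
\[ s(X;\,\cdot\,)\ :\ H_2(X;\Z)\lra \Z\cup\{-\infty\}. \]
We use its version over the field $\F$, defined in Section~\ref{sec:fillings}, and $s(K)$ will mean the Rasmussen invariant over $\F$. If a connected oriented surface $G\subset X\setminus \mathrm{int}\,B^4$ in the class $\alpha$ is bounded by a knot $K$ in the new boundary sphere, then
\begin{equation}\label{eq:genus}
2g(G)\ \ge\ s(K)+\alpha\cdot\alpha+s(X;\alpha).
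\end{equation}
This has the shape of the adjunction inequality of gauge theory, with $s(X;\alpha)$ in the role of the pairing with a basic class.

The difficulty is that $s(X;\alpha)$ is an infimum over all decorated surfaces in $X$, and it is not clear when it is finite. The lasagna module vanishes as soon as $X$ contains a sphere of positive square~\cite[Theorem 1.4]{ReW}. Ren and Willis prove finiteness for submanifolds of $\#^k\overline{\mathbb{CP}}{}^2$ and for certain 2-handlebodies. Exotic four-spheres detected by lasagna modules have recently been announced~\cite{O}; we do not use that work. The closed examples with finite invariant that we know from the literature all have $b_2^+=0$. One would like to know whether link homology sees the topology of a general three-manifold, and whether it gives sharp genus bounds in closed four-manifolds with indefinite intersection form. We answer both questions affirmatively.

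\subsection{Foams and their evaluation}

A coloring $c$ of a closed $GL(N)$ foam $F$ assigns to each facet a subset of $\{1,\dots,N\}$ whose size is the thickness of the facet, additively along the seams. The facets containing $i$ form a closed oriented surface $F_i(c)$. Those containing exactly one of $i,j$ form a closed surface $F_{ij}(c)$. Robert and Wagner~\cite{RW} set
\begin{equation}\label{eq:RW}
\brak{F,c}=(-1)^{s(F,c)}\,P(F,c)\prod_{i<j}(x_i-x_j)^{-\chi(F_{ij}(c))/2},
\end{equation}
where $s(F,c)$ is an explicit integer and the polynomial $P(F,c)$ comes from the dots. They prove that the poles cancel in the sum over $c$. Khovanov and Kitchloo~\cite{KK} show that the poles still cancel if each term is multiplied by suitable invertible power series depending on the Euler characteristics of the surfaces $F_i(c)$.

In a three-manifold these surfaces also have homology classes. One can deform the evaluation by factors that depend on these classes, and the factors need not be invertible. In Section~\ref{sec:eval} we find that the admissible deformations by powers of $x_i-x_j$ are those given by the dual unit ball of the Thurston norm.

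\subsection{The Thurston norm and the main results}

For a closed oriented surface $S$, let $\chi_-(S)$ be minus the Euler characteristic of the union of its non-sphere components. The Thurston norm $\|\alpha\|$ of an integral class in a closed oriented three-manifold $Y$ is the minimum of $\chi_-$ over embedded representatives. It extends to a seminorm on $H_2(Y;\R)$, see~\cite{Th}. By Gabai~\cite[Corollary 6.18]{Ga},
\begin{equation}\label{eq:Gabai}
2\|\alpha\|=\inf\Big\{\sum|r_k|\ :\ \sum r_k\sigma_k \text{ is a real singular cycle representing }\alpha\Big\}.
\end{equation}
In particular, the norm vanishes on spherical classes and does not increase under maps.

For a pair $(X,L)$, write $\oH(X,L)$ for the quotient of $H_2(X,L;\R)$ by the span of the image of $\pi_2(X)$. Put $\epsilon(\alpha)=2$ if $\alpha$ is nonzero in $\oH(X)$, and $\epsilon(\alpha)=0$ otherwise. Let $I=[0,1]$. Ambient manifolds are smooth, connected and oriented.

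\begin{theorem}\label{thm:norm}
For every closed three-manifold $Y$ and every $\alpha\in H_2(Y;\Z)$,
\[ s(Y\times I;\alpha)\ge\|\alpha\|+\epsilon(\alpha)
\qquad\text{and}\qquad
\lim_{m\to\infty}\frac{s(Y\times I;m\alpha)}{m}=\|\alpha\| .\]
The inequality is an equality if $\epsilon(\alpha)=2$ and $\alpha$ has a connected norm-minimizing representative.
\end{theorem}

\begin{theorem}\label{thm:torus}
Let $X$ be a closed four-manifold that fibers over the circle, with fiber $i:Y\to X$. For $\alpha\in i_*H_2(Y;\Z)$,
\[ s(X;\alpha)\ \ge\ \inf\{\|\beta\| : \beta\in H_2(Y;\R),\ i_*\beta=\alpha\}+\epsilon(\alpha). \]
In particular $s(X;0)=0$, and $|s(K)|\le 2g(G)$ for every null-homologous surface $G$ as in \eqref{eq:genus}.
\end{theorem}

The classes in these two theorems have square zero. Our main result has no such restriction.

\begin{theorem}\label{thm:main}
Let $Y$ be a closed three-manifold that fibers over the circle with fiber of positive genus, and let $p:X\to Y$ be an oriented circle bundle. Then for every $\alpha\in H_2(X;\Z)$,
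\[ s(X;\alpha)\ \ge\ \|p_*\alpha\|+\epsilon(\alpha). \]
\end{theorem}

The bound is attained, for instance, by every class of non-negative square in $T^4$ and by the classes $a[\Sigma_g]+b[T^2]$, $a,b\ge1$, in $\Sigma_g\times T^2$.

\begin{cor}\label{cor:adj}
Let $p:X\to Y$ be an oriented circle bundle over a closed aspherical three-manifold that has a fibered finite cover. For $G$ and $K$ as in \eqref{eq:genus},
\[ 2g(G)\ \ge\ s(K)+\alpha\cdot\alpha+\|p_*\alpha\|. \]
For a closed connected oriented surface $G\subset X$ in a non-torsion class $\alpha$,
\[ 2g(G)-2\ \ge\ |\alpha\cdot\alpha|+\|p_*\alpha\|. \]
\end{cor}

By Agol~\cite{Ag}, the corollary applies to all closed hyperbolic $Y$. Its second inequality is known. Kronheimer~\cite{Kr} proved it for products, and Friedl--Vidussi~\cite{FV} and Nagel~\cite{Na} for circle bundles, all using Seiberg--Witten theory. Our proof uses no gauge theory or Floer theory.

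\subsection{Plan of the paper}

Section~\ref{sec:eval} treats $GL(N)$ foams in a three-manifold. In Section~\ref{sec:fillings} we specialize to $N=2$ and characteristic two, define the invariant and study it under cyclic covers. In Section~\ref{sec:projection} we turn a decorated surface in $Y\times I$ into an embedded surface in $Y$, and deduce Theorems~\ref{thm:norm} and~\ref{thm:torus}. In Section~\ref{sec:bundles} we unroll a circle bundle in three directions and prove Theorem~\ref{thm:main}.

Several ingredients come from earlier work. Surfaces in a three-manifold modulo Bar-Natan's relations were studied by Asaeda and Frohman~\cite{AF}, and link homology in thickened surfaces by Asaeda--Przytycki--Sikora~\cite{APS} and Turaev--Turner~\cite{TT}. Weighting a foam evaluation by intersections with a curve appears in the anchored foams of Akhmechet and Khovanov~\cite{AK}. Following canonical generators through a movie is Rasmussen's method, which we use in the local form of Bar-Natan and Morrison~\cite{BNM}. For a connected null-homologous surface in $Y\times I$ bounded by a local knot, the genus bound is essentially the virtual Rasmussen inequality of Dye, Kaestner and Kauffman~\cite{DKK}. Rasmussen invariants in $\#^kS^1\times S^2$ and $\mathbb{RP}^3$ were constructed in~\cite{MMSW,MW}. Discarding the boundary of a large piece of an amenable cover is the classical F\o lner argument.

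Characteristic two removes the signs from cobordism maps and permits the fixed point count of Lemma~\ref{lem:cover}. We do not claim the corresponding statements over $\Q$, or for the undeformed lasagna module.

\section{Evaluation of $GL(N)$ foams in a three-manifold}\label{sec:eval}

Let $N\ge2$ and let $F$ be a closed $GL(N)$ foam in a closed three-manifold $Y$. The orientation of $Y$ cyclically orders the facets at each seam. This is all that \eqref{eq:RW} needs from an embedding. For $\mathbf a=(a_1,\dots,a_N)\in\oH(Y)^N$ define
\[ \brak{F}_{\mathbf a}=\sum_{c\,:\ [F_i(c)]=a_i\text{ for all }i}\brak{F,c}. \]
Orient $F_{ij}(c)$ by keeping the orientation of the facets containing $i$ and reversing it on those containing $j$. It is an embedded surface in the class $[F_i(c)]-[F_j(c)]$.

We use two properties of \eqref{eq:RW}, from the proof of \cite[Proposition 2.18]{RW}; see also \cite[Section 2]{KK}. First, permuting the colors permutes the variables. Second, let $\Sigma_1,\dots,\Sigma_r$ be the components of $F_{12}(c)$. For $A\subset\{1,\dots,r\}$ let $c_A$ be obtained by exchanging the colors $1$ and $2$ on $\Sigma_k$ for $k\in A$ (a Kempe move). Then
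\begin{equation}\label{eq:Kempe}
\brak{F,c_A}=U\,(x_1-x_2)^{-\chi(F_{12}(c))/2}\prod_{k\notin A}P_k\prod_{k\in A}(-1)^{\chi(\Sigma_k)/2}P_k^{(12)} .
\end{equation}
Here $U$ and $P_k$ are rational functions, independent of $A$ and without poles along $x_1=x_2$, and the superscript exchanges $x_1$ and $x_2$.

\begin{theorem}\label{thm:eval}
The evaluation $\brak F_{\mathbf a}$ lies in $\Z[x_1,\dots,x_N]$. If nonzero, it is divisible by
$\prod_{i<j}(x_i-x_j)^{\|a_i-a_j\|/2}$.
\end{theorem}

\begin{proof}
The only denominators are products of the distinct primes $x_i-x_j$. By symmetry it suffices to bound the order of vanishing along $x_1=x_2$.

A Kempe move along a sphere does not change $\mathbf a$. Group the colorings into orbits under such moves. By \eqref{eq:Kempe}, the sum over an orbit contains a factor $P_k-P_k^{(12)}$ for each sphere $\Sigma_k$, and this factor vanishes on $x_1=x_2$. The sum therefore has order at least $\chi_-(F_{12}(c))/2\ge\|a_1-a_2\|/2$.
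\end{proof}

The exponent cannot be improved for $\mathbf a=(a,0,\dots,0)$. Take a norm-minimizing surface for $a$, and discard components until no nonempty union of components is zero in $\oH(Y)$. As a foam of thickness one it has a single coloring of type $\mathbf a$, which contributes $\pm\prod_{j>1}(x_1-x_j)^{\|a\|/2}$.

\begin{cor}
Let $e:H_2(Y;\Z)\to2\Z$ be a homomorphism vanishing on spherical classes. The deformed evaluation
\[ \sum_c\brak{F,c}\prod_{i<j}(x_i-x_j)^{e(F_{ij}(c))/2} \]
is a polynomial for every foam $F\subset Y$ if and only if $|e(a)|\le\|a\|$ for all $a$.
\end{cor}

\begin{proof}
Sufficiency follows from the theorem. If the condition fails, some connected oriented surface $S$ has $e(S)<\chi(S)\le0$. Give it thickness one. The coloring by $1$ then contributes a pole along $x_1=x_2$, and no other coloring does.
\end{proof}

For $N=2$ a coloring is recorded by the orientation it gives to the thin surface $F_{12}$. If $x_1-x_2=1$ and coefficients are reduced modulo two, each coloring of a dotless foam contributes $1$. From now on we work directly with such counts of orientations.

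\section{Fillings and the lasagna $s$-invariant}\label{sec:fillings}

\subsection{Filtered homology of framed links}

Consider the Frobenius algebra $\F[x]/(x^2+x)$ with trace $1\mapsto0$, $x\mapsto1$, and the complex $C(D)$ that it assigns to a diagram $D$ of a link $J\subset S^3$, see~\cite{BN,Tu}. Shade the complement of a resolution in checkerboard fashion. Identify the idempotent $x$ on a circle with the orientation that has the shaded region on its left, and $1+x$ with the other orientation. Then $C(D)$ is spanned by resolutions with oriented circles. Its homology $\HH(J)$ has a basis given by the Seifert resolutions $D_o$, one for each orientation $o$ of $J$. We write elements as $v=\sum_o v_o\,o$.

Let $J$ be framed and let $D$ be a blackboard diagram of it. The \emph{weight} of a resolution with circles labelled by $1$ and $x$ is the number of labels $1$ minus the number of labels $x$. In the usual notation it equals $q-h-w$, where $w$ is the writhe. For $v\ne0$ let $\delta(v)$ be the largest $d$ such that $v$ is represented by a sum of labelled resolutions of weight at least $d$, and put $\delta(0)=\infty$. The Reidemeister maps are filtered and preserve the basis of orientations, so $\delta$ depends only on the framed link.

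Let $\tau$ reverse orientations. It is induced by the automorphism $x\mapsto x+1$, and so
\begin{equation}\label{eq:tau}
\delta(v+\tau v)\ge\delta(v)+2 .
\end{equation}
For a knot $K$ with framing $w$ and either orientation $o$, one has~\cite{Ra,MTV}
\begin{equation}\label{eq:knot}
\delta(o)=s(K)-1-w,\qquad \delta(o+\tau o)=s(K)+1-w .
\end{equation}

\subsection{Fillings and their evaluation}

A \emph{filling} $f$ of a compact four-manifold $X$ consists of
\begin{itemize}
\item disjoint input balls $B_1,\dots,B_k$ in the interior of $X$, where $k\ge0$;
\item a compact oriented surface $F$, properly embedded in the complement of their interiors, with a nowhere zero normal vector field (a framing);
\item a nonzero label $v_j\in\HH(J_j)$ for each framed link $J_j=F\cap\partial B_j$.
\end{itemize}
The spheres $\partial B_j$ are oriented as boundary components of the complement. The \emph{boundary} of $f$ is the framed link $L=F\cap\partial X$, and $f$ is \emph{closed} if $L$ is empty. The degree of $f$ is
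\[ \deg f=-\chi(F)-\sum_j\delta(v_j). \]

Any orientation $O$ of $F$ induces orientations $o_j$ of the input links. Put $v_O=\prod_j(v_j)_{o_j}\in\F$. Coning off the input links gives a class $[F,O]\in H_2(X,L;\Z)$. For $\xi\in\oH(X,L)$ define
\[ \brak f_\xi=\sum_{O\,:\,[F,O]=\xi}v_O\ \in\ \F . \]
The class $[F,O]$ determines the orientation that $O$ induces on $L$. Neither $\deg f$ nor $\brak f_\xi$ depends on the given orientation of $F$.

For closed $f$ let $F_+$ be the union of the components on which $O$ agrees with the given orientation, and $F_-$ the union of the others. Both carry the given orientation. Set
\[ \brak f=\sum_O v_O\;t_+^{[F_+]}t_-^{[F_-]}\ \in\ \F[H_2(X;\Z)\times H_2(X;\Z)] . \]

\begin{definition}
The invariant $s(X;\alpha)$ is the infimum of the integers $d$ such that $t_+^\alpha$ is a sum of evaluations $\brak f$ of closed fillings of degree at most $d$.
\end{definition}

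\begin{remark}
Ren and Willis show that the Lee lasagna module over $\Q$ has a canonical basis $x_{\alpha_+,\alpha_-}$ indexed by pairs of homology classes, and they define $s(X;\alpha)$ as the filtration degree of $x_{\alpha,0}$, see \cite[Section 1.2]{ReW}. The definition above is its counterpart over $\F$, with the module written as a group ring from the start. Our degree involves the homological grading, but that grading is zero on $x_{\alpha,0}$. The proofs below use only the definition given here.
\end{remark}

A surface $G$ as in \eqref{eq:genus} can be framed, and then $K$ has framing $-\alpha\cdot\alpha$. Label $K$ by the orientation induced from $G$. The evaluation is $t_+^\alpha$, and by \eqref{eq:knot} the degree is
\begin{equation}\label{eq:degG}
2g(G)-s(K)-\alpha\cdot\alpha .
\end{equation}
This proves \eqref{eq:genus}. The empty filling shows that $s(X;0)\le0$.

\begin{lemma}\label{lem:basic}
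Suppose $s(X;\alpha)\le d$. Then some closed filling $f$ with $\deg f\le d-\epsilon(\alpha)$ has $\brak f_\alpha=1$. The same holds if the sum defining $\brak f_\alpha$ is restricted to those $O$ for which $[F,O]$ lies in a given subgroup of $H_2(X;\Z)$ containing $\alpha$.
\end{lemma}

\begin{proof}
Since $[F,O]=[F_+]-[F_-]$, either sum is the value on $\brak f$ of a linear functional which takes $t_+^\alpha$ to $1$. This settles the case $\epsilon(\alpha)=0$.

If $\epsilon(\alpha)=2$, the functional vanishes on $t_-^\alpha$. Exchanging $t_+$ and $t_-$ amounts to replacing each label $v_j$ by $\tau v_j=v_j+(v_j+\tau v_j)$. Expanding and using \eqref{eq:tau}, we see that $t_+^\alpha+t_-^\alpha$ is a sum of evaluations of fillings of degree at most $d-2$. The functional is nonzero on one of them.
\end{proof}

\subsection{Cyclic covers}

Let $M\subset X$ be a properly embedded cooriented hypersurface, disjoint from the input balls and transverse to $F$ and $L$. Cut $X$ along $M$ and glue $n$ copies in a row. We say that the resulting manifold $X^{(n)}$, with its filling $f^{(n)}$ and surface $F^{(n)}$, is obtained by \emph{unrolling $n$ times along $M$}. Corners are rounded without comment. Since $\chi(F^{(n)})=n\chi(F)+\chi(F\cap M)$ and $F\cap M$ is a one-manifold,
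\begin{equation}\label{eq:degcover}
\deg f^{(n)}\le n\deg f .
\end{equation}
Gluing the two ends of $X^{(n)}$ gives an $n$-fold cyclic cover of $X$.

\begin{lemma}\label{lem:cover}
Let $n$ be a power of two and suppose $\brak f_\xi=1$. Then $F^{(n)}$ has an orientation $O$ that descends to the cyclic cover, pushes forward to $n\xi$, and satisfies $\brak{f^{(n)}}_{[F^{(n)},O]}=1$.
\end{lemma}

\begin{proof}
Sum $v_O$ over the orientations of the surface in the cyclic cover that push forward to $n\xi$. The deck group permutes these orientations and preserves $v_O$. Every orbit other than a fixed point has even size. The fixed points are the pullbacks of the orientations $O'$ of $F$ in the class $\xi$, and each contributes $v_{O'}^n=v_{O'}$. So the sum equals $\brak f_\xi=1$.

Whether an orientation of $F^{(n)}$ descends to the cover and pushes forward to $n\xi$ depends only on its relative class. The sum is therefore a sum of coefficients $\brak{f^{(n)}}_{\xi'}$, and one of them is $1$.
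\end{proof}

\section{From fillings to embedded surfaces}\label{sec:projection}

\subsection{State spaces spanned by orientations}

Let $Y$ be a compact three-manifold with a Morse function whose top level is $\partial Y$, if the boundary is nonempty. Nearby regular levels are identified by the gradient flow. For a closed one-manifold $W$ in a regular level, let $V(W)$ be the $\F$-vector space with basis the pairs $(\sigma,\xi)$, where $\sigma$ is an orientation of $W$ and $\xi\in\oH(Y,W)$ has boundary $\sigma$. A surface $S\subset Y$ from $W$ to $W'$ acts by
\[ V(S)(\sigma,\xi)=\sum_O(\sigma',\ \xi+[S,O]), \]
summed over the orientations $O$ of $S$ with $\partial(S,O)=\sigma'-\sigma$ for some orientation $\sigma'$ of $W'$. This is compatible with composition. If two one-cycles agree outside a disjoint union of balls, we identify the classes bounded by them by adding chains in those balls.

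The functor $V$ satisfies the three local relations of~\cite{BN} modulo two. A sphere or a torus in a ball has two orientations, which contribute equally. For the four-tube relation, fix an orientation of the surface without tubes. Each of the four disks is then cooriented into or out of the ball. Let $d_{ij}=1$ if disks $i$ and $j$ are cooriented alike, and $d_{ij}=0$ otherwise. The orientation extends over the tube from $i$ to $j$ exactly when $d_{ij}=1$, and its class is unchanged. The relation follows from $d_{12}+d_{34}=d_{13}+d_{24}$ in $\F$.

A link diagram $D$ in a level surface thus has a complex $V(D)$, obtained by applying $V$ to its cube of resolutions. The maps of~\cite{BN} for Reidemeister moves give homotopy equivalences, and births, deaths and saddles give chain maps. For a diagram in a disk, $V(D)$ is a sum of copies of $C(D)$ indexed by $\oH(Y)$.

\begin{lemma}\label{lem:moves}
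The homology of $V(D)$ has basis $(D_o,\xi)$, where $o$ runs over the orientations of the link. The coefficient of $(D_o,\xi)$ in the class of a cycle is its coefficient in the cycle. On homology, a Reidemeister or Morse move takes $(D_o,\xi)$ to
$\sum_O(D'_{o'},\xi+[O])$.
Here $O$ runs over the orientations of the link cobordism that start at $o$, the orientation $o'$ is its other end, and $[O]$ is the class of its projection to $Y$.
\end{lemma}

\begin{proof}
An oriented resolution orients each edge of $D$. The differential preserves these edge orientations and the class $\xi$, so the complex splits accordingly. In a nonzero summand two edges point into each crossing. If they are adjacent, exactly one smoothing is compatible. If they are opposite, both are, and the saddle between them is an isomorphism. A summand with a crossing of the second kind is therefore acyclic. The remaining summands are one-dimensional and correspond to orientations of the link.

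The maps and homotopies for a Reidemeister move are products outside a disk. They preserve the coarser splitting by $\xi$ and by the orientation of the diagram outside this disk. The tangle in the disk has no closed components, so each summand has homology of dimension at most one. An isomorphism of lines over $\F$ takes the basis vector to the basis vector. For Morse moves the formula is immediate from the definition of $V$.
\end{proof}

\subsection{The projection theorem}

\begin{theorem}\label{thm:proj}
Let $Y$ be a compact three-manifold and $f$ a filling of $Y\times I$ whose boundary is a framed link $L\subset\partial Y\times(0,1)$ with blackboard diagram $D\subset\partial Y$. Suppose $\brak f_\xi=1$, and let $o$ be the orientation of $L$ determined by $\xi$. Then there is a properly embedded compact oriented surface $S\subset Y$ without sphere components such that $\partial S=D_o$, the class of $S$ is the projection of $\xi$, and
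\[ -\chi(S)\le\deg f . \]
\end{theorem}

\begin{proof}
We first present $F$ as a movie of link diagrams in the level surfaces of $Y$. Isotope each input link into a single face of its ball. Shrink the ball and place it so that its projection meets that of $F$ only along this face, with $F$ leaving the face in the direction of increasing Morse function. An input then appears in the movie as the birth of a blackboard diagram $D_j$ of $J_j$ in a small disk. Orient the level surfaces so that $D_j$ represents $J_j$ rather than its mirror; the same choice works for all $j$.

By general position the projection of $F$ misses the critical points, and the rest of the movie consists of isotopies, Reidemeister moves and Morse moves~\cite{CS}. Represent $v_j$ by a cycle in $C(D_j)$ whose terms have weight at least $\delta(v_j)$. To the birth of $D_j$ assign the chain map that inserts this cycle. Apply the composite of all the maps to the generator $(\emptyset,0)$. The result is a cycle $z\in V(D)$. By Lemma~\ref{lem:moves}, the coefficient of $(D_o,\xi)$ in $z$ is $\brak f_\xi=1$.

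Now expand $z$ at the chain level. Each matrix entry of a Reidemeister or Morse map is a sum of surfaces embedded between two levels. Their Euler characteristic is $1$ for a birth or death, $-1$ for a saddle, and $0$ for the second and third Reidemeister moves. For a first Reidemeister move it is minus the change in writhe~\cite{BN}.

The first Reidemeister moves are the zeros of the normal vector field on $F$ given by the $I$-direction, and the changes in writhe are their signs, up to one overall sign. This vector field agrees with the framing along $\partial F$. Since $F$ is framed, the changes add up to zero. So the Euler characteristics contributed by all the moves add up to $\chi(F)$.

At an input, a circle labelled $1$ is created by a disk, because $1$ is the sum of the two orientations. A circle labelled $x$ is created by a disk with a prescribed orientation, which we call \emph{marked}. Thus $z$ is a sum of terms, each given by an embedded surface $S'\subset Y$ with some number $d$ of marked disks, and
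\[ \chi(S')-2d\ \ge\ \chi(F)+\sum_j\delta(v_j)=-\deg f . \]
Such a term is the sum over all orientations of $S'$ that respect the marked disks.

For some term, the number of these orientations with boundary $D_o$ and class $\xi$ is odd. Every sphere component of this $S'$ contains a marked disk. Otherwise, reversing the orientation of the sphere would pair off the orientations being counted, as in Theorem~\ref{thm:eval}. So $S'$ has at most $d$ sphere components. Choose one of the orientations and delete the spheres. The resulting surface $S$ has the required boundary and class, and $\chi(S)\ge\chi(S')-2d$.
\end{proof}

\subsection{Thickened three-manifolds and mapping tori}

\begin{proof}[Proof of Theorem~\ref{thm:norm}]
If a closed filling has $\brak f_\alpha=1$, Theorem~\ref{thm:proj} gives a closed surface $S$ with $\|\alpha\|\le\chi_-(S)=-\chi(S)\le\deg f$. Lemma~\ref{lem:basic} now gives the lower bound.

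The intersection form of $Y\times I$ vanishes. Given a closed oriented surface in $Y\times I$, put an input ball with an unknot on each component and label it by the induced orientation. By \eqref{eq:degG}, the invariant of its class is at most twice the sum of the genera of its components. This proves the case of equality.

For the limit, choose a norm-minimizing surface for $\alpha$, with $k$ components of positive genus. For each such component $S_j$, choose a map $u$ from $S_j$ to a small circle about $0\in D^2$ that is onto on fundamental groups. In a neighbourhood $S_j\times D^2\subset Y\times I$, the equation $z^m=u(y)$ defines a connected $m$-fold cover of $S_j$. Replace each sphere component by $m$ parallel copies. This gives $s(Y\times I;m\alpha)\le m\|\alpha\|+2k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:torus}]
Denote the infimum in the statement by $\nu$, and suppose $s(X;\alpha)\le d$. Apply Lemma~\ref{lem:basic} with the subgroup of classes whose intersection with the fiber is zero in $H_1(Y;\Z)$. We obtain a filling $f$ of degree at most $d-\epsilon(\alpha)$ whose restricted sum is $1$. Make it transverse to $Y$ and put $L=F\cap Y$.

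Unroll $n=2^r$ times along $Y$ to get a filling of $Y\times[0,n]$. For any orientation of $F^{(n)}$ all the copies of $L$ are homologous. The condition that they be null-homologous is therefore determined by the orientation at one end, and it is invariant under the deck group of the cyclic cover. So the proof of Lemma~\ref{lem:cover} applies to the restricted sums. It gives an orientation $O$ as in that lemma for which $L$ is null-homologous in $Y$. Reorient $F^{(n)}$ by $O$.

If $L$ is nonempty, cap it off by a connected oriented surface in $Y\times[-1,0]$. Cap off the other end by the translate of this surface, reflected into $Y\times[n,n+1]$. On each cap put one input ball, with an unknot framed so that the framing of $F^{(n)}$ extends. Label it by the orientation extending $O$. These labels force the orientations at both ends. Hence the resulting closed filling has coefficient $1$ at the class $\zeta\in\oH(Y)$ of the extended orientation.

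Since $L$ has finitely many orientations, the degree of this filling is at most $n\deg f+C$, with $C$ independent of $n$. The two caps cancel in $X$, so $i_*\zeta=n\alpha$ in $\oH(X)$. Spherical classes of $X$ come from $Y$, and therefore $\|\zeta\|\ge n\nu$. By Theorem~\ref{thm:proj}, $n\nu\le n\deg f+C$. Letting $n$ grow gives $\nu\le d-\epsilon(\alpha)$.

The last assertion follows from \eqref{eq:genus}, applied to both orientations of $X$.
\end{proof}

\section{Circle bundles and the adjunction inequality}\label{sec:bundles}

Let $p:X\to Y$ be as in Theorem~\ref{thm:main}, and let $\Sigma\subset Y$ be a connected fiber. Both $X$ and $Y$ are aspherical. By Lemma~\ref{lem:basic}, the theorem reduces to the following statement.

\begin{prop}\label{prop:main}
If $f$ is a closed filling of $X$ with $\brak f_\alpha=1$, then $\deg f\ge\|p_*\alpha\|$.
\end{prop}

When $\alpha\cdot\alpha\ne0$, the ends of an unrolled filling cannot be capped off. Instead we unroll until the base is a handlebody and then estimate the contribution of the boundary.

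By \eqref{eq:Gabai} and the Hahn--Banach theorem, there is a real singular 2-cocycle $\kappa$ on $Y$ with $\kappa(p_*\alpha)=\|p_*\alpha\|$ and with absolute value at most $1/2$ on every simplex. Averaging over orderings of vertices, we take $\kappa$ alternating. Let $\omega$ be a closed 2-form in the same class. There is an alternating 1-cochain $\psi$ such that
\begin{equation}\label{eq:psi}
\int_c\omega=\kappa(c)+\psi(\partial c)
\end{equation}
for every smooth 2-chain $c$. We use the same letters for pullbacks. The \emph{cost} of a finite graph $P$ with parametrized edges, mapped to $Y$, is
\[ \mathrm{cost}(P)=\sum_{\text{edges }e}\big(7+|\psi(e)|\big). \]

\subsection{Unrolling to a handlebody}

Call a framed tangle in a circle bundle over a surface \emph{flat} if its projection is a generic immersion and its framing is the direction of the fibers. Any framed tangle that is flat near its endpoints can be made flat by an isotopy rel endpoints, inserting kinks to adjust the framing. We regard the projection as a graph. Its vertices are the double points, the endpoints, and one extra point on each closed component.

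Let $n_1,n_2,n_3$ be powers of two. We proceed in three steps.

\emph{Step 1.} Isotope $f$ so that $F\cap p^{-1}(\Sigma)$ is a flat link, with projection $P_0\subset\Sigma$. The graph $P_0$ is now fixed. Unroll $n_1$ times along $p^{-1}(\Sigma)$. The base becomes $Y_1\cong\Sigma\times[0,n_1]$. The boundary of the new filling $f_1$ projects to two copies of $P_0$.

\emph{Step 2.} Choose a non-separating simple closed curve $a\subset\Sigma$ such that the annulus $M=a\times[0,n_1]$ meets both copies of $P_0$ transversely, away from the vertices. Isotope $f_1$ rel boundary so that it meets $p^{-1}(M)$ in a flat tangle. Unroll $n_2$ times along $p^{-1}(M)$. The new base $Y_2$ is the product of an interval and a connected surface with nonempty boundary, so it is a handlebody.

The boundary of the new filling $f_2$ is a flat link with projection $P\subset\partial Y_2$. Each edge of $P_0$ has at most $2n_2$ complete lifts in $P$. The other edges lie in or end on the two end copies of $M$. Their number is bounded, and their images in $Y$ come from a finite list, independently of $n_2$. Thus
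\begin{equation}\label{eq:cost}
\mathrm{cost}(P)\le 2n_2\,\mathrm{cost}(P_0)+C_1,
\end{equation}
where $C_1$ may depend on $n_1$ but not on $n_2$.

\emph{Step 3.} The bundle over $Y_2$ is trivial. Unroll $n_3$ times along a generic section to get a filling $f_3$ of $Y_2\times[0,n_3]$, with surface $F_3$. Lemma~\ref{lem:cover}, applied at each of the three steps, gives an orientation $O$ of $F_3$ whose class has coefficient $1$ and satisfies
\[ \int_{F_3,O}\omega=n_1n_2n_3\|p_*\alpha\| . \]
Here and below the input links are coned off. By \eqref{eq:degcover},
\begin{equation}\label{eq:deg3}
\deg f_3\le n_1n_2n_3\deg f .
\end{equation}

The surface $F_3$ still meets $Y_2\times\{0\}$ and $Y_2\times\{n_3\}$, in two copies of a tangle that does not depend on $n_3$. Attach $Y_2\times[-1,0]$. View it as a product cobordism, rel boundary, from $Y_2\times\{0\}$ to the handlebody
\[ (\partial Y_2\times[-1,0])\cup (Y_2\times\{-1\}). \]
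In this handlebody $Y_2\times\{-1\}$ is a regular neighbourhood of a graph, so the tangle can be isotoped off it. Extend $F_3$ by the trace of the isotopy. Arrange that the new end tangle in $\partial Y_2\times(-1,0]$ is flat and joins the rest of the boundary smoothly. Do the same at the top. These choices are made independently of $n_3$ and $O$.

From now on $C$ denotes constants that may depend on $n_1$ and $n_2$, but not on $n_3$ or $O$. We have only added collars to $F_3$, so the degree and the coefficient are unchanged, and
\begin{equation}\label{eq:area}
\int_{F_3,O}\omega\ \ge\ n_1n_2n_3\|p_*\alpha\|-C .
\end{equation}
The boundary is now a link $L\subset\partial Y_2\times(-1,n_3+1)$, framed by the vertical direction and oriented by $O$. It projects to a fixed graph $\Gamma=P\cup Q$, where $Q$ is the projection of the two end tangles. It passes at most $n_3+1$ times over a generic point of $P$ and once over a generic point of $Q$. We take $Q$ in general position, except that it leaves $P$ tangentially at its endpoints.

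\subsection{Seifert circles on the boundary}

A diagram of $L$ may have on the order of $n_3^2$ crossings. However, it can be drawn with few Seifert circles. Let $|P|$ be the number of edges of $P$.

\begin{lemma}\label{lem:Seifert}
After a small horizontal isotopy, $L$ has a blackboard diagram in a regular neighbourhood of $\Gamma$ with at most $4(n_3+1)|P|+C$ Seifert circles. In this neighbourhood the Seifert circles are homotopic to closed paths that together consist of at most $n_3+1$ traversals of each edge of $P$ and at most $C$ further edges of $\Gamma$.
\end{lemma}

\begin{proof}
Traverse $P$ in both directions, each time displaced slightly to the right. This gives an oriented immersed curve $\widehat P$. Each edge of $P$ gives two edges of $\widehat P$ and each double point gives four more, so $\widehat P$ has at most $4|P|$ edges. Doing the same to $Q$ enlarges $\widehat P$ to an oriented graph $\widehat\Gamma$. At each of its vertices all branches point into a common open half-plane.

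Push the oriented link $L$ to its right, so that it runs over $\widehat\Gamma$ in the positive direction. Then make a much smaller generic horizontal perturbation. Both steps are $C^1$-small, so they form an isotopy that preserves the vertical framing. Call the resulting diagram $D$.

Near each edge or vertex of $\widehat\Gamma$, all strands of $D$ cross a family of parallel transversals in the same direction. Seifert smoothing preserves this property. Each Seifert circle therefore follows a nontrivial closed oriented edge path in $\widehat\Gamma$. Together the circles use each edge as often as $D$ does.

A closed oriented path either uses an edge over $Q$ or runs through an entire edge of $\widehat P$. The edges over $Q$ are used at most $C$ times in total, and each edge of $\widehat P$ is traversed at most $n_3+1$ times. This bounds the number of circles.

Collapse $\widehat\Gamma$ onto $\Gamma$ and remove from the paths their passages along $Q$. What remains consists of closed paths and at most $C$ arcs. They turn only at vertices of $P$. So they consist of entire edges of $P$, except at the two ends of each arc.
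\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:main}]
Apply Theorem~\ref{thm:proj} to $f_3$ and the diagram of Lemma~\ref{lem:Seifert}. We obtain a surface $S\subset Y_2$ without sphere components, bounded by the Seifert circles, with $-\chi(S)\le\deg f_3$. Its closed components are null-homologous and have $\chi\le0$, so we may discard them.

Homotope $\partial S$ to the paths of the lemma. Insert three constant edges in each boundary circle; the alternating cochain $\psi$ vanishes on them. The number $m$ of boundary edges then satisfies
\[ m\le 13(n_3+1)|P|+C . \]
The resulting singular surface and the projection of $(F_3,O)$ have the same class in $H_2(Y_2,\Gamma;\R)$. So $\omega$ has the same integral over both.

Triangulate $S$ with these $m$ boundary edges and no interior vertices. There are $m-2\chi(S)$ triangles. By \eqref{eq:psi} and the bound on $\kappa$,
\[ \int_S\omega\ \le\ -\chi(S)+\frac m2+|\psi(\partial S)|\ \le\ -\chi(S)+(n_3+1)\,\mathrm{cost}(P)+C . \]
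Together with \eqref{eq:deg3} and \eqref{eq:area} this gives
\[ n_1n_2n_3\big(\|p_*\alpha\|-\deg f\big)\ \le\ (n_3+1)\,\mathrm{cost}(P)+C . \]
Divide by $n_3$ and let $n_3\to\infty$. Then use \eqref{eq:cost}, divide by $n_2$ and let $n_2\to\infty$. We get
\[ n_1\big(\|p_*\alpha\|-\deg f\big)\ \le\ 2\,\mathrm{cost}(P_0). \]
The right side does not depend on $n_1$, so $\|p_*\alpha\|\le\deg f$.
\end{proof}

This completes the proof of Theorem~\ref{thm:main}.

\begin{proof}[Proof of Corollary~\ref{cor:adj}]
Pull the bundle back to a fibered cover of $Y$ of degree $n$. Its fiber has positive genus because $Y$ is aspherical. Let $\tilde\alpha$ be the transfer of $\alpha$. Since $p_*\tilde\alpha$ pushes forward to $np_*\alpha$, we have $\|p_*\tilde\alpha\|\ge n\|p_*\alpha\|$ by \eqref{eq:Gabai}.

For the first inequality, pull back the filling of degree \eqref{eq:degG}. Its labels allow only one orientation, so its coefficient at $\tilde\alpha$ is $1$. Apply Proposition~\ref{prop:main} and divide by $n$.

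For the second, put one input ball on $G$ and label the unknot by the sum of its two orientations. By \eqref{eq:knot}, the degree is $2g(G)-2-\alpha\cdot\alpha$. Every orientation of the pullback has $v_O=1$. Only the lifted orientation has class $\tilde\alpha$, because the others push forward to $j\alpha$ with $j<n$. Proposition~\ref{prop:main} gives $2g(G)-2-\alpha\cdot\alpha\ge\|p_*\alpha\|$. Reversing the orientation of the circle fibers changes the sign of $\alpha\cdot\alpha$.
\end{proof}

\subsection{Examples}

$\quad$

{\it Example 1:} Let $X=\Sigma_g\times T^2$ with $g\ge1$, viewed as a circle bundle over $\Sigma_g\times S^1$. Let $\alpha=a[\Sigma_g]+b[T^2]$ with $a,b\ge1$. Then $\alpha\cdot\alpha=2ab$ and $\|p_*\alpha\|=a(2g-2)$. Resolve the intersections of $a$ copies of $\Sigma_g$ with $b$ copies of $T^2$. The result is a connected surface with $-\chi=a(2g-2)+2ab$. By \eqref{eq:genus} and Theorem~\ref{thm:main},
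\[ s(\Sigma_g\times T^2;\alpha)=a(2g-2)+2=K_X\cdot\alpha+2, \]
where $K_X$ is the canonical class of the product complex structure.

\medskip

{\it Example 2:} A nonzero class $\alpha\in H_2(T^4;\Z)$ with $\alpha\cdot\alpha\ge0$ can be brought by $SL(4,\Z)$ to the form $a[T^2\times \mathrm{pt}]+b[\mathrm{pt}\times T^2]$ with $a\ge1$ and $b\ge0$. If $b\ge1$, Example 1 applies. If $b=0$, the class is represented by a connected torus, as in the proof of Theorem~\ref{thm:norm}. In both cases $s(T^4;\alpha)=2$.

\medskip

{\it Example 3:} Let $X$ be a mapping torus, or a circle bundle as in Corollary~\ref{cor:adj}. A connected null-homologous surface in $X\setminus\mathrm{int}\,B^4$ bounded by the torus knot $T(a,b)$ has genus at least $(a-1)(b-1)/2$, as it does in the four-ball.

\end{document}
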